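\documentclass[leqno,12pt]{amsproc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HC}{\mathcal{HC}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\len}[1]{\langle #1\rangle}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\opr}{\overline{\operatorname{pr}}}
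\newcommand{\Compact}{\operatorname{K}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\CB}{CB}

\begin{document}
\title[Second Adjointness for Real Groups]{The Second Adjoint Theorem for Real Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bernstein's second adjoint theorem for smooth Fr\'echet modules over the Harish-Chandra algebra of an arbitrary real reductive group, and for an arbitrary parabolic subgroup. In the same generality we construct an operator algebra over which parabolic induction of operator modules has a two-sided adjoint.
\end{abstract}

\maketitle

\section{Introduction}

Let $P=LN$ be a parabolic subgroup of a reductive group $G$. For smooth representations of $p$-adic groups, parabolic induction from $L$ to $G$ obeys two reciprocity laws:
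\begin{enumerate}[\rm (a)]
\item Frobenius reciprocity, which says that its left adjoint is parabolic restriction along $P$; and
\item Bernstein's second adjoint theorem \cite{Ber87}, which says that its right adjoint is parabolic restriction along the opposite subgroup $\bar P=L\bar N$.
\end{enumerate}
The first law carries over to real groups. The second fails for general smooth representations of real groups, and one has to look for a category in which it survives.

Crisp and Higson proposed two candidates in \cite{CH16}. One consists of smooth Fr\'echet modules over Harish-Chandra's Schwartz algebra $\HC(G)$. The other consists of operator modules, with $C^*_r(L)$ replaced by a non-self-adjoint subalgebra. In both settings they proved a second adjoint theorem for a model of the even principal series of $SL(2,\R)$. In \cite{CH17} they formulated the Fr\'echet statement for real reductive groups, with Bernstein's geometric unit map. They proved it for $SL(2,\R)$ using intertwining integrals and wave packets, and said that they expected it to hold in general. Yom Din \cite{YD} then treated all groups, but only tempered representations of finite length. On the operator side, Crisp \cite{Cri} showed that the change of algebra is needed: if $P\neq G$, then parabolic induction of operator $C^*_r(L)$-modules has no strongly continuous right adjoint.

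In this article we shall prove the general statement. For every real reductive group $G$ and every $P$, Bernstein's unit map induces an isomorphism
\[
\Hom_G(\Ind_P^G Y,X)\cong \Hom_L(Y,\Res_{\bar P}^G X)
\]
for all smooth Fr\'echet modules $X$ over $\HC(G)$ and $Y$ over $\HC(L)$ (Theorem~\ref{thm-main}). As a consequence, tempered parabolic restriction is exact on the whole category.

The proof uses neither intertwining operators nor wave packets. The counit is the constant term at infinity of a function with values in the algebra $\HC(G)$ itself. Extracting constant terms from the differential equations supplied by the center of the enveloping algebra is Harish-Chandra's idea \cite{HC75}. The connection between asymptotics and second adjointness is familiar from Casselman's pairing and from \cite{BezK,YD}, and related maps of $L^2$-spaces are constructed in \cite{DKKS}. An approach through the wave equation is also mentioned, without details, in \cite{CH17}. What we add is a way of solving Harish-Chandra's equation in an arbitrary tempered module, where the center does not act through a finite-dimensional quotient. It rests on a spectral gap for the center acting on $L^2(G)$.

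In the last section we shall extend the operator module theorem of \cite[Section 4.3]{CH16} to all $G$ and $P$. We construct a dense, holomorphically closed subalgebra of $C^*_r(L)$ over which parabolic induction, with values in operator $C^*_r(G)$-modules, has a two-sided adjoint (Theorem~\ref{thm-operator}). That section is independent of the Fr\'echet theorem, and it does use the Knapp--Stein theory.

\section{Categories of Tempered Modules}

Throughout, $G$ is the group of real points of a connected reductive group over $\R$, and $K$ is a maximal compact subgroup. We take $L$ to be stable under the Cartan involution, and put $\delta(\ell)=|\det(\Ad_\ell\colon \fn\to\fn)|$.

We shall regard functions on $G$, elements of $G$, and elements of the enveloping algebra $U(\fg)$ as distributions on $G$. Until Section~\ref{sec-op}, juxtaposition denotes convolution and a dot denotes the pointwise product. For $\ell\in L$ we write
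\[
\tilde\ell=\delta(\ell)^{1/2}\,\ell .
\]
We use a tilde, too, for the corresponding twist of other distributions on $L$, such as elements of $U(\fl)$. Constants $C$, $c$, $d$ may change from line to line.

\subsection{The Harish-Chandra Algebra}

Let $\len g=1+\operatorname{dist}(K,gK)$, so that $\len{gh}\le \len g\len h$ and $\|\Ad_g\|\le e^{c\len g}$. Harish-Chandra's $K$-bi-invariant function $\Xi=\Xi_G$ satisfies $\Xi(g^{-1})=\Xi(g)$ and, for large $d$,
\begin{equation}\label{eq-Xi}
\int_K\Xi(gkh)\,dk=\Xi(g)\Xi(h),\qquad \int_G\Xi(g)^2\len g^{-d}\,dg<\infty .
\end{equation}
On the positive chamber it lies between $e^{-\rho}$ and $Ce^{-\rho}\len{\,\cdot\,}^d$. See \cite[Section 4.5]{Wal}. By Weyl group invariance the upper bound persists outside the chamber. Combining it with the lower bound for $L$ and the Cartan decomposition of $L$, we get
\begin{equation}\label{eq-XiL}
\delta(\ell)^{1/2}\,\Xi_G(\ell)\le C\,\Xi_L(\ell)\len\ell^d\qquad(\ell\in L).
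\end{equation}

Put $\|f\|_k=\sup_g|f(g)|\,\Xi(g)^{-1}\len g^k$. The Fr\'echet algebra $\HC(G)$ consists of the smooth functions $f$ with $\|ufv\|_k<\infty$ for all $k\geq 0$ and $u,v\in U(\fg)$. We need two standard estimates.

\begin{lemma}\label{lem-sandwich}
We have $\|f_1gf_2\|_k\le C\,\Xi(g)\len g^k\|f_1\|_{k+d}\|f_2\|_k$. Hence for each continuous seminorm $q$ on $\HC(G)$ there are a continuous seminorm $q'$ and an exponent $d$ such that
\[
q(f_1\tilde\ell f_2)\le \Xi_L(\ell)\len\ell^d\,q'(f_1)\,q'(f_2)\qquad(\ell\in L).
\]
\end{lemma}

\begin{proof}
Since $\len x\le\len y\len g\len{g^{-1}y^{-1}x}$, the quantity $\len x^k|(f_1gf_2)(x)|$ is at most
\[
\|f_1\|_{k+d}\|f_2\|_k\len g^k\int_G\Xi(y)\len y^{-d}\,\Xi(g^{-1}y^{-1}x)\,dy .
\]
Replace $y$ by $k_1yk_2$ and average over $k_1,k_2\in K$. By \eqref{eq-Xi} the integral equals $C\,\Xi(g)\Xi(x)$. For the second assertion, absorb the derivatives into $f_1$ and $f_2$ and use \eqref{eq-XiL}.
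\end{proof}

\begin{lemma}[Compare \cite{Ber88}]\label{lem-L2}
The algebra $\HC(G)$ and its topology are also defined by the seminorms $\|\len{\,\cdot\,}^k\cdot(ufv)\|_{L^2}$.
\end{lemma}

\begin{proof}
These seminorms are continuous by \eqref{eq-Xi}. Conversely, a local parametrix for a high power of a Laplacian expresses $f$ as a sum of four terms $\phi h\phi'$. Here $\phi,\phi'\in C_c(G)$ are fixed and $h$ is a fixed derivative $ufv$. With $\check\phi(x)=\phi(x^{-1})$ we have
\[
|(\phi h\phi')(g)|\le\int_G|h(x)|\,\bigl(|\check\phi|\,g\,|\check\phi'|\bigr)(x)\,dx .
\]
The second factor vanishes unless $\len g\le C\len x$, and it is at most $C\,\Xi(g)\Xi(x)$ by Lemma~\ref{lem-sandwich}. The Cauchy--Schwarz inequality now gives $\|\phi h\phi'\|_k\le C\|\len{\,\cdot\,}^{k+d}\cdot h\|_{L^2}$.
\end{proof}

\subsection{Parabolic Induction and Restriction}

The symbol $\otimes$ will denote the completed projective tensor product. Balanced tensor products are its quotients by the closed span of the balancing relations.

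\begin{definition}[{\cite{CH16,CH17}}]
A \emph{tempered module} over $G$ is a Fr\'echet $\HC(G)$-module $X$ for which $\HC(G)\otimes_{\HC(G)}X\to X$ is an isomorphism.
\end{definition}

Let $\Sch(G)\subseteq\HC(G)$ be the dense subalgebra of Schwartz functions in the sense of real algebraic geometry \cite{AG}. Every smooth Fr\'echet representation $X$ of moderate growth satisfies $\Sch(G)\otimes_{\Sch(G)}X\cong X$. The tempered modules are those such representations on which the action of $\Sch(G)$ extends continuously to $\HC(G)$, and their morphisms are the continuous $G$-maps. Balancing over $G$, $\Sch(G)$ or $\HC(G)$ gives the same result, which we denote by $\otimes_G$. For these facts see \cite[Sections 2 and 3]{CH17}.

Let $\cE=\HC(G/N)$ be the space of functions $e$ on $G/N$ for which $k\mapsto[\ell\mapsto\delta(\ell)^{1/2}e(k\ell)]$ is a smooth map from $K$ to $\HC(L)$. Define $\cF=\HC(\bar N\backslash G)$ symmetrically. The group $G$ acts on both by translation, and $L$ acts by
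\[
(e\ell)(x)=\delta(\ell)^{-1/2}e(x\ell^{-1}),\qquad (\ell y)(x)=\delta(\ell)^{-1/2}y(\ell^{-1}x)
\]
for $e\in\cE$ and $y\in \cF$. We shall use the following consequences of the Iwasawa decomposition from \cite[Section 4]{CH17}, where they are noted to hold for all $G$ and $P$.
\begin{enumerate}[\rm (a)]
\item The spaces $\cE$ and $\cF$ are tempered bimodules, and $\cE\otimes_LY$ is the usual normalized smooth induced representation $\Ind_P^GY$.
\item The module actions give isomorphisms
\begin{equation}\label{eq-EF}
\Sch(G/N)\otimes_L\HC(L)\cong\cE,\qquad \HC(L)\otimes_L\Sch(\bar N\backslash G)\cong\cF .
\end{equation}
\end{enumerate}
Tempered parabolic restriction is the functor $\Res_{\bar P}^GX=\cF\otimes_GX$.

Integration over $N$ identifies $\Sch(G/N)$ with the $N$-coinvariants of $\Sch(G)$, and likewise for $\bar N$. Tensoring the two integration maps with $\HC(G)$ extends them to continuous maps $\pr\colon\HC(G)\to\cE$ and $\opr\colon\HC(G)\to\cF$. They are $G$-equivariant on the left and the right respectively, they have dense range, and
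\begin{equation}\label{eq-pr}
\pr(fn\tilde\ell)=\pr(f)\ell,\qquad \opr(\tilde\ell\bar nf)=\ell\,\opr(f).
\end{equation}

\section{The Constant Term}

Choose a cocharacter over $\R$ that defines $P$ and $L$, and let $H\in\fl$ be its derivative. Thus $\exp(2\pi iH)=1$ in $G_\C$, and $L$ is the centralizer of $H$. The eigenvalues of $\operatorname{ad}H$ are positive integers on $\fn$ and negative integers on $\bar\fn$. Put $a_t=\exp(tH)$. Then $\Xi_L(\ell a_t)=\Xi_L(\ell)$ and $\len{a_t}\le C(1+|t|)$.

\subsection{The Center of the Enveloping Algebra}

Let $\mathfrak h$ be a Cartan subalgebra of $\fl_\C$, let $W_\C$ be the Weyl group of $(\fg_\C,\mathfrak h)$, and put $r=|W_\C|$. Under the Harish-Chandra isomorphism the polynomial $\prod_{w\in W_\C}(s-wH)$ corresponds to a polynomial
\[
z(s)=\sum_{j=0}^r z_js^j
\]
with coefficients in the center $Z(\fg)$ of $U(\fg)$.

The Harish-Chandra homomorphism $\gamma\colon Z(\fg)\to Z(\fl)$ has the property that $z-\widetilde{\gamma(z)}\in\bar\fn\,U(\fg)\,\fn$ for all $z\in Z(\fg)$. By \eqref{eq-pr} it follows that
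\begin{equation}\label{eq-center}
ze=e\gamma(z),\qquad yz=\gamma(z)y\qquad(e\in\cE,\ y\in\cF).
\end{equation}
Since $H$ is a root of the polynomial, we have
\begin{equation}\label{eq-root}
\sum_j\gamma(z_j)H^j=0,\qquad\text{and so}\qquad u_0:=\sum_jz_j\tilde H^j\in\bar\fn\,U(\fg).
\end{equation}

The next lemma is the only place where the Fr\'echet theorem draws on the Plancherel theorem.

\begin{lemma}\label{lem-gap}
Let $\Re s=-\kappa$ with $0<\kappa<1/8$. There is an operator on $L^2(G)$, of norm at most $\kappa^{-r}$ and commuting with left and right translations, that inverts $z(s)$ on the smooth vectors of the right regular representation.
\end{lemma}

\begin{proof}
By \cite{HC76}, $L^2(G)$ is a direct integral of representations induced from the representations $\sigma\otimes e^{i\nu}$ of Levi subgroups $M\exp\fa$, where $\sigma$ is in the discrete series of $M$ and $\nu\in\fa^*$. The infinitesimal character is $\lambda+i\nu$, relative to a Cartan subalgebra $\ft\oplus\fa$. Here $\ft$ is the Lie algebra of a compact torus, and twice the Harish-Chandra parameter $\lambda$ is the differential of a character of that torus.

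The element $z(s)$ acts in this representation by a product of $r$ numbers $s-(\lambda+i\nu)(H')$, where $H'\in(\ft\oplus\fa)_\C$ is conjugate to $H$. Since $\exp(2\pi iH')=1$, we can write $H'=iX+Y$ with $X\in\ft$ and $Y\in\fa$. The complex conjugate $-iX+Y$ satisfies the same equation, so $\exp(4\pi X)=1$. Therefore
\[
\Re\,(\lambda+i\nu)(H')=\lambda(iX)\in\tfrac14\Z .
\]
So each of the $r$ factors has modulus at least $\kappa$, and we may invert $z(s)$ fiberwise.
\end{proof}

\begin{proposition}\label{prop-resolvent}
Let $X$ be a left or right tempered module. If $-1/8<\Re s<0$, then $z(s)$ is invertible on $X$, and $z(s)^{-1}x$ is holomorphic in $s$ for each $x\in X$. For each continuous seminorm $q$ there are $q'$ and $d$ with
\[
q\bigl(z(s)^{-1}x\bigr)\le\Bigl(\frac{1+|s|}{|\Re s|}\Bigr)^d q'(x).
\]
\end{proposition}

\begin{proof}
We treat $X=\HC(G)$ first, by a commutator argument of a familiar kind. Fix a nonnegative $\phi\in C_c^\infty(G)$ of integral one. For $n\ge1$ let $\omega$ be the convolution of $\min(\len{\,\cdot\,},n)$ with $\phi$. Then $\omega\ge1$, and $\omega$ is comparable to $\min(\len{\,\cdot\,},n)$, uniformly in $n$. If $v\in\fg\, U(\fg)$, then $\phi v$ has integral zero. Since $|\len{gy^{-1}}-\len g|\le\len y$, the function $\omega v$ is therefore bounded, uniformly in $n$.

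Let $f\in\HC(G)$ and $h=z(s)^{-1}f\in L^2(G)$. Both $h$ and $\omega^k\cdot h$ are smooth vectors for right translation, where $\omega^k$ is the pointwise power. Regard $z(s)$ as a left-invariant differential operator. By the Leibniz rule,
\[
z(s)(\omega^k\cdot h)=\omega^k\cdot f+\sum_i\phi_i\cdot(hv_i),\qquad|\phi_i|\le C(1+|s|)^r\omega^{k-1},
\]
where the $v_i$ form a fixed finite subset of $U(\fg)$. Since $hv_i=z(s)^{-1}(fv_i)$, Lemma~\ref{lem-gap} bounds $\|\omega^k\cdot z(s)^{-1}f\|_{L^2}$ by
\[
\kappa^{-r}\Bigl(\|\omega^k\cdot f\|_{L^2}+C(1+|s|)^r\sum_i\|\omega^{k-1}\cdot z(s)^{-1}(fv_i)\|_{L^2}\Bigr).
\]
By induction on $k$, this is at most $((1+|s|)/\kappa)^{r(k+1)}$ times a continuous seminorm of $f$ that is independent of $n$ and $s$. Let $n\to\infty$, replace $f$ by $ufv$, and apply Lemma~\ref{lem-L2}. This proves the proposition's estimate for $\HC(G)$.

The operator $z(s)^{-1}$ is a bimodule map on $\HC(G)$. So it acts, with the same kind of estimate, on $X\cong\HC(G)\otimes_GX$, and similarly on right modules. Holomorphy follows from the estimate and the identity
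\[
z(s)^{-1}-z(s')^{-1}=z(s)^{-1}\bigl(z(s')-z(s)\bigr)z(s')^{-1}.\qedhere
\]
\end{proof}

\subsection{A Differential Equation}

Let $X$ be a tempered module. We shall call a smooth function $\psi\colon\R\to X$ \emph{moderate} if $q(\psi^{(j)}(t))$ is polynomially bounded on $\R$, for every $j$ and every continuous seminorm $q$. We shall call it \emph{negligible} if in addition each $q(\psi^{(j)}(t))$ is $O(e^{-t/2})$ as $t\to+\infty$.

If $\psi$ is negligible, then its Laplace transform $\widehat\psi(s)=\int_\R e^{-st}\psi(t)\,dt$ is holomorphic for $-1/2<\Re s<0$. It decreases rapidly on vertical lines, locally uniformly in $\Re s$. Put
\[
\Delta=\sum_jz_j\frac{d^j}{dt^j}.
\]

\begin{definition}
Let $\psi\colon \R\to X$ be a smooth function for which $\Delta\psi$ is negligible. Its \emph{constant term} is
\[
\CT(\psi)=\psi(0)-\frac1{2\pi i}\int_{\Re s=-\kappa}z(s)^{-1}\,\widehat{\Delta\psi}(s)\,ds\ \in X .
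\]
By Proposition~\ref{prop-resolvent} and Cauchy's theorem, the integral converges and is independent of $\kappa\in(0,1/8)$.
\end{definition}

\begin{lemma}\label{lem-CT}
The constant term is linear in $\psi$, and it commutes with continuous $Z(\fg)$-linear maps between tempered modules. Moreover:
\begin{enumerate}[\rm (a)]
\item If $\psi$ is negligible, then $\CT(\psi)=0$.
\item If $\Delta\psi=0$, then $\CT(\psi)=\psi(0)$.
\item For each $q$ there are $q'$ and $d$ such that, for all $\psi$ and $\kappa$,
\[
q(\CT\psi)\le q(\psi(0))+\kappa^{-d}\sum_{j\le d}\int_\R e^{\kappa t}\,q'\bigl((\Delta\psi)^{(j)}(t)\bigr)\,dt .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence and (b) are clear. In (a) we have $\widehat{\Delta\psi}(s)=z(s)\widehat\psi(s)$, so the assertion is the Fourier inversion formula. For (c), combine Proposition~\ref{prop-resolvent} with the fact that $s^j\widehat{\Delta\psi}(s)$ is the Laplace transform of $(\Delta\psi)^{(j)}$.
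\end{proof}

\subsection{A Pairing on the Harish-Chandra Algebra}

We now take $X=\HC(G)$.

\begin{proposition}\label{prop-beta}
For $f_1,f_2\in\HC(G)$ the function $\psi(t)=f_1\tilde a_tf_2$ is moderate, and $\Delta\psi$ is negligible. The bilinear map
\[
\beta(f_1,f_2)=\CT(\psi)\in\HC(G)
\]
is continuous and has the following properties.
\begin{enumerate}[\rm (a)]
\item For each $q$ there are $q'$ and $d$ such that
\[
q\bigl(\beta(f_1\tilde\ell,f_2)\bigr)\le\Xi_L(\ell)\len\ell^d\,q'(f_1)\,q'(f_2)\qquad(\ell\in L).
\]
\item $\beta(g_1f_1,f_2g_2)=g_1\beta(f_1,f_2)g_2$ for $g_1,g_2\in G$.
\item $\beta(f_1\tilde\ell,f_2)=\beta(f_1,\tilde\ell f_2)$ for $\ell\in L$.
\item $\beta(f_1n,\bar nf_2)=\beta(f_1,f_2)$ for $n\in N$ and $\bar n\in\bar N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi_\ell(t)=f_1\tilde\ell\tilde a_tf_2$. Its derivatives are $f_1\tilde\ell\tilde a_t\tilde H^jf_2$, so it is moderate by Lemma~\ref{lem-sandwich}. Using \eqref{eq-root}, write $u_0=\sum_iY_iu_i$, where $Y_i\in\bar\fn$ and $[H,Y_i]=-m_iY_i$ with $m_i\ge1$. Since the $z_j$ are central,
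\[
(\Delta\psi_\ell)^{(j)}(t)=f_1\tilde\ell\tilde a_tu_0\tilde H^jf_2
=\sum_ie^{-m_it}\,f_1\Ad_\ell(Y_i)\,\tilde\ell\tilde a_t\,u_i\tilde H^jf_2 .
\]
Apply Lemma~\ref{lem-sandwich} to the first expression for all $t$, and to the second for $t\ge0$. As $\|\Ad_\ell\|\le e^{c\len\ell}$, any given continuous seminorm of $(\Delta\psi_\ell)^{(j)}(t)$ is at most
\[
\min\bigl(1,e^{c\len\ell-t}\bigr)(1+|t|)^d\;\Xi_L(\ell)\len\ell^d\,q'(f_1)\,q'(f_2),
\]
for suitable $q'$ and $d$. In particular $\Delta\psi_\ell$ is negligible.

Now use Lemma~\ref{lem-CT}(c) with $\kappa=1/(10\len\ell)$. Splitting the integral at $t=c\len\ell$, we find that
\[
\int_\R e^{\kappa t}\min\bigl(1,e^{c\len\ell-t}\bigr)(1+|t|)^d\,dt\le C\len\ell^{d+1}.
\]
This proves (a), and the case $\ell=1$ gives continuity.

Item (b) holds because translations commute with $Z(\fg)$. Item (c) holds because $\ell$ commutes with $a_t$. As for (d), let $X\in\fn$ and $Y\in\bar\fn$ have $\operatorname{ad}H$-eigenvalues $m$ and $-m'$. The moderate functions
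\[
f_1X\tilde a_tf_2=e^{-mt}f_1\tilde a_tXf_2\quad\text{and}\quad f_1\tilde a_tYf_2=e^{-m't}f_1Y\tilde a_tf_2
\]
are negligible. So $\beta(f_1X,f_2)=0=\beta(f_1,Yf_2)$ by Lemma~\ref{lem-CT}(a). Since $\beta$ is continuous and $N$ and $\bar N$ are connected, (d) follows.
\end{proof}

\section{The Second Adjoint Theorem}

\subsection{The Counit}

\begin{lemma}\label{lem-counit}
There is a continuous $G$-bimodule map $\varepsilon\colon\cE\otimes_L\cF\to\HC(G)$ such that
\[
\varepsilon\bigl(\pr(f_1)\otimes\opr(f_2)\bigr)=\beta(f_1,f_2)\qquad(f_1,f_2\in\Sch(G)).
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop-beta}(a), and by \eqref{eq-Xi} for the group $L$, the formula
\[
f_1\otimes b\otimes f_2\longmapsto\int_Lb(\ell)\,\beta(f_1\tilde\ell,f_2)\,d\ell
\]
defines a continuous map from $\Sch(G)\otimes\HC(L)\otimes\Sch(G)$ to $\HC(G)$. It is a $G$-bimodule map by (b). By (c), (d) and \eqref{eq-pr} it descends to
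\[
\Sch(G/N)\otimes_L\HC(L)\otimes_L\Sch(\bar N\backslash G),
\]
which is $\cE\otimes_L\cF$ by \eqref{eq-EF}. To obtain the stated formula, let $b$ run through an approximate identity in $C_c^\infty(L)$.
\end{proof}

\subsection{The Unit}

The unit is Bernstein's, as adapted to real groups in \cite{CH17}. Let
\[
\Theta\colon\Sch(G)\cong\Sch(G)\otimes_G\Sch(G)\longrightarrow\cF\otimes_G\cE
\]
be the map with $\Theta(f_1f_2)=\opr(f_1)\otimes\pr(f_2)$. By \eqref{eq-pr},
\begin{equation}\label{eq-Theta}
\Theta(\tilde\ell_1\bar n\,f\,n\tilde\ell_2)=\ell_1\Theta(f)\ell_2 .
\end{equation}

Choose smooth, compactly supported probability measures $\bar\mu$ on $\bar N$ and $\mu$ on $N$. The product map identifies $\bar N\times L\times N$ with a Zariski open subset of $G$. So for $\phi\in\Sch(L)$ the distribution $\bar\mu\tilde\phi\mu$ belongs to $\Sch(G)$ and depends continuously on $\phi$ \cite{AG}. Define
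\begin{equation}\label{eq-unit}
\eta(\phi)=\Theta(\bar\mu\tilde\phi\mu).
\end{equation}

By \eqref{eq-Theta}, the right-hand side is a translation-invariant distribution in each of the variables $\bar\mu$ and $\mu$. It therefore depends on them only through their total masses. Conjugation by $L$ preserves total mass, so \eqref{eq-Theta} shows that $\eta$ is an $L$-bimodule map. Tensoring on the right with $\HC(L)$ extends it to a continuous bimodule map
\[
\eta\colon\HC(L)\longrightarrow\cF\otimes_G\cE .
\]

\subsection{The Adjunction}

\begin{lemma}\label{lem-open-cell}
Let $f\in\Sch(G)$, let $\phi\in\Sch(L)$, and put $\Phi=\bar\mu\tilde\phi\mu$. Then
\[
\pr\bigl(\beta(f,\Phi)\bigr)=\pr(f)\phi\quad\text{and}\quad\opr\bigl(\beta(\Phi,f)\bigr)=\phi\,\opr(f).
\]
\end{lemma}

\begin{proof}
Put $\bar\mu_t=a_t\bar\mu a_t^{-1}$. By Lemma~\ref{lem-CT} and \eqref{eq-pr}, $\pr(\beta(f,\Phi))$ is the constant term of the moderate $\cE$-valued function
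\[
\psi(t)=\pr(f\tilde a_t\Phi)=\pr(f\bar\mu_t)\,a_t\phi .
\]
We compare it with $\psi_0(t)=\pr(f)\,a_t\phi$, which is moderate because $t\mapsto a_t\phi$ is moderate in $\HC(L)$.

The map $Y\mapsto f\exp(Y)$ from $\bar\fn$ to $\Sch(G)$ is smooth, and $\Ad_{a_t}$ contracts $\bar\fn$ at least as fast as $e^{-t}$. So $f\bar\mu_t-f$ and all its $t$-derivatives are $O(e^{-t})$ in $\Sch(G)$ as $t\to+\infty$. Hence $\psi-\psi_0$ is negligible. On the other hand, by \eqref{eq-center} and \eqref{eq-root},
\[
\Delta\psi_0(t)=\pr(f)\,a_t\Bigl(\sum_j\gamma(z_j)H^j\Bigr)\phi=0 .
\]
Parts (a) and (b) of Lemma~\ref{lem-CT} now give $\CT(\psi)=\psi_0(0)=\pr(f)\phi$.

The second identity is proved in the same way, using
\[
\opr(\Phi\tilde a_tf)=\phi a_t\,\opr(a_t^{-1}\mu a_t\,f)
\]
and the fact that $\Ad_{a_t^{-1}}$ contracts $\fn$.
\end{proof}

\begin{theorem}\label{thm-main}
Let $G$ be any real reductive group and let $P$ be any parabolic subgroup. The map \eqref{eq-unit} is the unit of an adjunction
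\[
\Hom_G(\Ind_P^GY,X)\cong\Hom_L(Y,\Res_{\bar P}^GX),
\]
where $X$ and $Y$ range over all tempered modules over $G$ and $L$. The counit is $\varepsilon$.
\end{theorem}

\begin{proof}
We must show that the compositions
\begin{gather*}
\cE\otimes_L\HC(L)\xrightarrow{\mathrm{id}\otimes\eta}\cE\otimes_L\cF\otimes_G\cE\xrightarrow{\varepsilon\otimes\mathrm{id}}\HC(G)\otimes_G\cE\longrightarrow\cE,\\
\HC(L)\otimes_L\cF\xrightarrow{\eta\otimes\mathrm{id}}\cF\otimes_G\cE\otimes_L\cF\xrightarrow{\mathrm{id}\otimes\varepsilon}\cF\otimes_G\HC(G)\longrightarrow\cF
\end{gather*}
are the module actions.

For $f,f_1,f_2\in\Sch(G)$, the last two arrows of the first line take $\pr(f)\otimes\Theta(f_1f_2)$ to
\[
\beta(f,f_1)\pr(f_2)=\pr\bigl(\beta(f,f_1f_2)\bigr).
\]
By continuity they take $\pr(f)\otimes\Theta(\Phi)$ to $\pr(\beta(f,\Phi))$ for every $\Phi\in\Sch(G)$. So by Lemma~\ref{lem-open-cell} the first composition takes $\pr(f)\otimes\phi$ to $\pr(f)\phi$. These tensors span a dense subspace.

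Likewise the second composition takes $\phi\otimes\opr(f)$ to $\opr(\beta(\bar\mu\tilde\phi\mu,f))$, which is $\phi\,\opr(f)$.
\end{proof}

The following corollary was proved for modules of finite length in \cite{YD}.

\begin{corollary}
Tempered parabolic restriction takes short exact sequences of tempered modules to short exact sequences.
\end{corollary}

\begin{proof}
Evaluation at the identity identifies $\Hom_G(X,\Ind_{\bar P}^GY)$ with the space of $L$-maps from $\Sch(\bar N\backslash G)\otimes_GX$ to $Y$. When $Y$ is tempered, \eqref{eq-EF} identifies this space with $\Hom_L(\Res_{\bar P}^GX,Y)$; this is the Frobenius reciprocity of \cite[Section 5]{CH17}. So $\Res_{\bar P}^G$ has both a left and a right adjoint, and it preserves kernels and cokernels. In our categories these are the ordinary kernel and the quotient by the closure of the range.
\end{proof}

\section{Second Adjointness for Operator Modules}\label{sec-op}

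We follow the conventions of \cite[Section 2]{CH16} and \cite{BlM} for operator algebras, operator modules and the Haagerup tensor product $\otimes_h$. Assume that $P\ne G$, and write $A=C^*_r(G)$.

\subsection{The Reduced Group C*-Algebra}

Let $I$ be the set of $L$-conjugacy classes of pairs consisting of a Levi subgroup $M\exp\fa\subseteq L$ and a discrete series representation $\sigma$ of $M$. Choose representatives with every $\fa$ inside one fixed maximal split abelian subspace. Each $\fa$ contains $H$. To each $i\in I$ are attached the following objects, from whose names we shall omit the index.
\begin{enumerate}[\rm (a)]
\item The Euclidean space $V=\fa^*\cong\fa$, and the stabilizer $W\subseteq O(V)$ of $\sigma$ in the Weyl group of $(G,\fa)$. The analogous group $W_L$ for $L$ is the stabilizer of $H$ in $W$.
\item The Hilbert spaces $\cH_L$ and $\cH_G=\Ind_{K\cap L}^K\cH_L$ that carry the representations of $L$ and $G$ induced from $\sigma\otimes e^{i\lambda}$, for $\lambda\in V$.
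\item The normalized unitary intertwining operators $U_{w,\lambda}$, on $\cH_G$ for $w\in W$ and on $\cH_L$ for $w\in W_L$. For $w\in W_L$ the former are induced from the latter. They are smooth in $\lambda$ on each isotypic subspace of the maximal compact subgroup, and $U_{w_1,w_2\lambda}U_{w_2,\lambda}$ is a constant multiple of $U_{w_1w_2,\lambda}$. See \cite{KS} and \cite[Section 2]{Art}.
\end{enumerate}

We shall use two known theorems. First, by \cite[Theorem 6.8 and Section 7]{CCH}, there are $c_0$-direct sum decompositions
\begin{align*}
C^*_r(L)&\cong\bigoplus_{i\in I}C_0\bigl(V,\Compact(\cH_L)\bigr)^{W_L},\\
C^*_r(G/N)&\cong\bigoplus_{i\in I}C_0\bigl(V,\Compact(\cH_L,\cH_G)\bigr)^{W_L}.
\end{align*}
The algebra $A$ acts on the $i$th summand of $C^*_r(G/N)$ through its projection onto a direct summand $A_i\cong C_0(V,\Compact(\cH_G))^W$. Two indices give the same summand of $A$ if their pairs are $G$-conjugate, and orthogonal summands otherwise. The number of indices sharing a summand is bounded by the order of the restricted Weyl group of $G$.

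Second, the normal subgroup $W'$ of those $w\in W$ for which $U_{w,0}$ is a scalar on $\cH_G$ is the Weyl group of a root system in $V$. Moreover the operators $U_{w,0}$ on $\cH_G$, for $w$ in a set of representatives of $R=W/W'$, are linearly independent. See \cite[Section 13]{KS} and \cite[Section 2]{Art}.

Following Wassermann \cite{Was}, we may suppose that $U_{w,\lambda}=U_{w,0}$ for all $\lambda$. Indeed, on each finite-dimensional isotypic subbundle of $V\times\cH_G$ we can average the trivial connection over $W$, and then trivialize by parallel transport along rays from $0$. The same applies to $\cH_L$ and $W_L$.

We shall also identify $V$ with its open unit ball $\Omega$ through the map $\lambda\mapsto\lambda/\sqrt{1+|\lambda|^2}$, so that polynomials on $\Omega$ are bounded. Group elements act on operator-valued functions on $\Omega$ by moving the variable and conjugating by $U_{w,0}$.

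\subsection{An Operator Algebra}

Choose a unit normal $\alpha$ to each reflecting hyperplane of $W'$, with $\alpha(H)\ge0$, and view it as a linear function on $\Omega$. Let $\varpi$ be the product of these functions. Factor it as $\varpi=\varpi_L\varpi_N$, according to whether $\alpha(H)=0$ or $\alpha(H)>0$. The group $W_L$ permutes the factors of $\varpi_N$, so $\varpi_N$ is $W_L$-invariant. For a scalar- or operator-valued function $b$ put
\[
\partial(b)(\lambda)=\sum_{w\in W'}(b/\varpi)(w\lambda)\qquad(\varpi(\lambda)\ne0).
\]

The polynomials form a free module over the $W'$-invariant polynomials, with bases $\{\xi_j\}$ and $\{\zeta_j\}$ such that $\partial(\zeta_j\xi_k)=\delta_{jk}$ \cite{Dem}. This says that the square matrices $[w(\zeta_j/\varpi)]$ and $[w(\xi_k)]$ are mutually inverse. Multiplying them in the other order gives
\begin{equation}\label{eq-dual}
\sum_j\xi_j\,w(\zeta_j)=\delta_{w,1}\,\varpi\qquad(w\in W').
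\end{equation}
Only finitely many systems $(V,W,W')$ occur, and we make the same choices for equal systems. As a result all the bounds below are uniform in $i$.

\begin{definition}
Put $\cH=\cH_G\oplus\cH_L$. Let $O$ be the algebra of functions $b=\sum_j\xi_jb_j$, where each $b_j\in C_0(\Omega,\Compact(\cH))$ is constant on $W'$-orbits. We give $O$ the matrix norms that come from the injective homomorphism
\[
b\longmapsto b\oplus m(b),\qquad m(b)=\bigl[\partial(\zeta_jb\,\xi_k)\bigr]_{j,k},
\]
into the $C^*$-algebra $C_0(\Omega,\Compact(\cH\oplus\cH^{|W'|}))$.
\end{definition}

Here $m(b)$ is the matrix of multiplication by $b$ in the basis $\{\xi_j\}$. Its entries are combinations of the $b_j$ with invariant polynomial coefficients, and conversely $b_j=\sum_km(b)_{jk}\,\partial(\zeta_k)$. So $b\mapsto(b_j)$ is a complete isomorphism onto a finite direct sum of $C^*$-algebras, and $O$ is complete.

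It follows that $\partial$, the action of $W_L$, and multiplication by any polynomial with bounded operator coefficients are completely bounded on $O$. If $b$ is constant on $W'$-orbits, then $m(b)$ is diagonal with entries $b$. So on such functions the matrix norms are the $C^*$-norms.

Form the $c_0$-direct sum of the fixed-point algebras, and split it into corners according to $\cH=\cH_G\oplus\cH_L$:
\[
\bigoplus_{i\in I}O^{W_L}=\begin{bmatrix}D&E\\F&B\end{bmatrix}.
\]
The algebras $D$ and $B$ have contractive approximate units. These are finite sums over $i$ of functions $\chi p$, where $\chi\in C_0(\Omega)^W$ takes values in $[0,1]$ and $p$ is a finite sum of isotypic projections. They act as approximate units on $E$ and $F$ too.

Elements of $A_i$ are constant on $W'$-orbits, and the functions $\chi p$ for $\cH_G$ belong to $A_i$. So there is a nondegenerate, completely contractive homomorphism $A\to D$. Thus $E$ is an operator $A$-$B$-bimodule and $F$ is an operator $B$-$A$-bimodule.

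\begin{lemma}\label{lem-dense}
The inclusion $B\to C^*_r(L)$ is completely contractive. Its range is dense and closed under the holomorphic functional calculus.
\end{lemma}

\begin{proof}
The first assertion is clear. Let $b$ be a smooth, compactly supported function from $\Omega$ into a finite-dimensional subspace of $\Compact(\cH_L)$. Smooth $W'$-antisymmetric functions are divisible by $\varpi$, so each $\partial(\zeta_jb)$ is smooth. By \eqref{eq-dual}, $b=\sum_j\xi_j\partial(\zeta_jb)$ lies in $O$. Averaging over $W_L$ proves density.

For fixed $\lambda$ the scalar matrices $m(\xi_j)(\lambda)$ commute, so they can be made triangular simultaneously. The diagonal entries define characters of the polynomial algebra that agree with evaluation at $\lambda$ on invariants. These characters are evaluations at points of $W'\lambda$. Hence $m(b)(\lambda)$ is similar to a block triangular matrix with diagonal entries $b(w\lambda)$, where $w\in W'$. So the spectral radius of $b\in B$ is the same in $B$ as in $C^*_r(L)$.

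Now adjoin units, and suppose that $b\in B$ is invertible in $C^*_r(L)$. Choose $b'\in B$ close to its inverse. Then $1-bb'$ and $1-b'b$ have spectral radius less than one, so $b$ is invertible in $B$.
\end{proof}

The next argument is the standard one for Morita contexts of operator algebras \cite{BMP}.

\begin{lemma}\label{lem-Morita}
Multiplication gives completely isometric isomorphisms
\[
E\otimes_{hB}F\cong D,\qquad F\otimes_{hD}E\cong B,\qquad E\otimes_{hB}C^*_r(L)\cong C^*_r(G/N).
\]
\end{lemma}

\begin{proof}
Since $\cH_G$ is induced from $\cH_L$, the two spaces contain the same irreducible projective representations of $W_L$. So each finite-rank invariant projection on $\cH_G$ is a finite sum $\sum_k s_ks_k^*$, with the $s_k\colon\cH_L\to\cH_G$ equivariant and of finite rank. Multiplying by $\chi^{1/2}$, we can write each member of the approximate unit of $D$ as $u=\sum_k e_kf_k$. Here $(e_k)$ is a contractive row over $E$ and $(f_k)$ is a contractive column over $F$.

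The map $d\mapsto\sum_k e_k\otimes f_kd$ from $D$ to $E\otimes_{hB}F$ is completely contractive. Its two compositions with the multiplication map are given by the left action of $u$, so they converge pointwise to the identity. This proves the first isomorphism. The same formula proves the third, and exchanging $\cH_G$ and $\cH_L$ proves the second.
\end{proof}

\subsection{The Two Adjunctions}

We shall show that $A\to D$ behaves like a Frobenius extension of rings.

\begin{proposition}\label{prop-Frob}
There is a completely bounded $A$-bimodule map $\tau\colon D\to A$, and there are finitely many multipliers $x_a,y_a$ of $D$, acting completely boundedly on $D$, $E$ and $F$, such that
\begin{equation}\label{eq-quasi}
\sum_ax_a\,\tau(y_ad)=d=\sum_a\tau(dx_a)\,y_a\qquad(d\in D).
\end{equation}
\end{proposition}

\begin{proof}
We work first with a single index $i$. Define
\[
\tau(d)=\frac1{|W_L|}\sum_{w\in W}w(d/\varpi_N)=\frac1{|W_L|}\sum_{w\in W/W'}w\bigl(\partial(\varpi_Ld)\bigr).
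\]
The two expressions agree because $W'$ acts trivially on $\Compact(\cH_G)$. The second shows that $\tau$ is a completely bounded bimodule map into $A_i$.

The operators $U_{w,0}$ give a projective representation of $R$ on $\cH_G$. By linear independence, it contains every irreducible representation of the corresponding twisted group algebra. Each isotypic subspace is a nonzero tempered representation of the nonamenable group $G$, so it is infinite-dimensional. Therefore $\cH_G$ is a multiple of the twisted regular representation of $R$. So there are mutually orthogonal projections $S_\rho$, for $\rho\in R$, with sum $1$ and with $w(S_\rho)=S_{w\rho}$. Together with \eqref{eq-dual} this gives
\begin{equation}\label{eq-dual2}
\sum_{j,\rho}\xi_jS_\rho\;w(\zeta_jS_\rho)=\delta_{w,1}\,\varpi\qquad(w\in W).
\end{equation}

For $a=(j,\rho)$ put
\[
x_a=\frac1{|W_L|}\sum_{v\in W_L}v(\xi_jS_\rho),\qquad y_a=\sum_{v\in W_L}v(\zeta_jS_\rho/\varpi_L).
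\]
The reflections belonging to the factors of $\varpi_L$ generate a subgroup of $W_L$ that fixes $S_\rho$. Summing over this subgroup first, we see that $y_a$ is a polynomial. So $x_a$ and $y_a$ are $W_L$-invariant polynomials with bounded operator coefficients.

By \eqref{eq-dual2}, for $w\in W$ we have
\[
\sum_ax_a\,w(y_a)=\frac1{|W_L|}\sum_{\substack{v,v'\in W_L\\ v=wv'}}v(\varpi/\varpi_L)=\begin{cases}\varpi_N&w\in W_L\\0&w\notin W_L.\end{cases}
\]
Consequently
\begin{gather*}
\sum_ax_a\tau(y_ad)=\frac1{|W_L|}\sum_{w\in W}\Bigl(\sum_ax_a\,w(y_a)\Bigr)w(d/\varpi_N)=d,\\
\sum_a\tau(dx_a)y_a=\frac1{|W_L|}\sum_{w\in W}w\Bigl((d/\varpi_N)\sum_ax_a\,w^{-1}(y_a)\Bigr)=d .
\end{gather*}

Finally, partition $I$ into finitely many subsets, in each of which the summands $A_i$ are distinct. The number of indices $a$ and all the bounds are uniform in $i$. So over each subset we may take the direct sum of the maps $\tau$, and of the multipliers (padded with zeros). Add the resulting maps, and take the disjoint union of the families of multipliers.
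\end{proof}

\begin{theorem}\label{thm-operator}
For every real reductive group $G$ and proper parabolic subgroup $P$, the operator algebra $B$ is a dense, holomorphically closed subalgebra of $C^*_r(L)$. On operator $C^*_r(L)$-modules, the functor $E\otimes_{hB}-$ is parabolic induction. There are natural isomorphisms
\begin{align*}
\CB_B(F\otimes_{hA}X,Y)&\cong\CB_A(X,E\otimes_{hB}Y),\\
\CB_A(E\otimes_{hB}Y,X)&\cong\CB_B(Y,F\otimes_{hA}X)
\end{align*}
for all operator modules $X$ over $A=C^*_r(G)$ and $Y$ over $B$.
\end{theorem}

\begin{proof}
The first two assertions follow from Lemmas~\ref{lem-dense} and~\ref{lem-Morita}. For each adjunction it suffices to give a completely bounded unit and counit that satisfy the triangle identities \cite[Section 2.3]{CH16}.

For the first adjunction, the unit is $A\to D\cong E\otimes_{hB}F$ and the counit is the product $F\otimes_{hA}E\to B$. The identities follow from associativity.

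For the second, the counit is $e\otimes f\mapsto\tau(ef)$. The unit is
\[
B\cong F\otimes_{hD}E\longrightarrow F\otimes_{hA}E,\qquad fe\longmapsto\sum_afx_a\otimes y_ae .
\]
The right-hand side is a completely bounded bilinear function of $f$ and $e$. It is balanced over $D$, because by \eqref{eq-quasi}
\[
\sum_afdx_a\otimes y_ae=\sum_{a,a'}fx_{a'}\otimes\tau(y_{a'}dx_a)y_ae=\sum_{a'}fx_{a'}\otimes y_{a'}de .
\]
So the unit is a well-defined, completely bounded $B$-bimodule map. The two triangle compositions are
\begin{gather*}
e'\otimes fe\longmapsto\sum_a\tau(e'fx_a)y_ae=e'fe,\\
fe\otimes f'\longmapsto\sum_afx_a\tau(y_aef')=fef',
\end{gather*}
by \eqref{eq-quasi} again. These are the module actions.
\end{proof}

\begin{remark}
For the even principal series of $SL(2,\R)$ we have $W=W'=\Z/2\Z$ and $W_L=1$. The corresponding summand of $B$ consists of the functions in $C_0(\R)$ whose odd part is differentiable at $0$. This is the algebra of \cite[Section 4.3]{CH16}.

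As in that paper, the unit in Theorem~\ref{thm-operator} has been normalized to be bounded at infinity, and we do not identify it with the geometric unit \eqref{eq-unit}. In higher rank the algebra $B$ also involves a choice of trivialization of $V\times\cH_L$. We have not shown that this can be chosen so that $B$ contains all of $\HC(L)$.
\end{remark}

\end{document}
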